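\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand\BF{\mathbf F}
\newcommand\BN{\mathbf N}
\newcommand\BZ{\mathbf Z}
\newcommand\BR{\mathbf R}
\newcommand\BU{\mathbf U}
\newcommand\Bk{\mathbf k}
\newcommand\Bm{\mathbf m}
\newcommand\Bi{\mathbf i}
\newcommand\CF{\mathcal F}
\newcommand\CL{\mathcal L}
\newcommand\CN{\mathcal N}
\newcommand\CT{\mathcal T}
\newcommand\FD{\mathfrak D}
\newcommand\Ql{\bar{\mathbf Q}_l}
\newcommand\la{\lambda}
\newcommand\vt{\vartheta}
\newcommand\ve{\varepsilon}
\newcommand\lp{\langle}
\newcommand\rp{\rangle}
\newcommand\vQ{\overrightarrow{Q}}
\newcommand\qbin[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\para#1{\par\medskip\textbf{#1}\addtocounter{thm}{1}}
\def\remarks#1{\par\medskip\noindent\textbf{Remarks #1}\addtocounter{thm}{1}}

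\begin{document}

\title{Monodromy of Lusztig's sheaves for affine quivers and their foldings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vQ$ be an affine quiver without oriented cycles, and $\delta$ its null
root. On the regular semisimple representations of dimension $n\delta$,
Lusztig's sheaves give graded representations of the symmetric group $S_n$.
In this paper we show, uniformly in types $\widetilde A, \widetilde D,
\widetilde E$, that every graded piece is a direct sum of Young permutation
modules. Equivalently, the inverse Kostka transforms of the corresponding
imaginary simple modules of the KLR algebra have non-negative graded
characters. We also prove the ungraded statement for all foldings of $\vQ$.
\end{abstract}

\maketitle

\begin{center}{\sc Introduction}\end{center}
\medskip

Let $\vQ$ be a quiver, and $\BU_v^-$ the negative half of the associated
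quantum group. Lusztig [L1] realized a monomial in the generators of $\BU_v^-$
as a complex $L_{\Bm}$ on a representation space of $\vQ$. Its stalk at $M$ is
the cohomology of the variety $\CF_{\Bm}(M)$ of flags of subrepresentations of
a fixed type $\Bm$, and the simple summands of these complexes form the
canonical basis. The symmetrizable types are reached by folding, that is, by
taking traces of a diagram automorphism [L2]. By Varagnolo-Vasserot [VV] and
Rouquier [R], the multiplicities of the simple summands are the graded
characters of the simple modules of the KLR algebra. Foldings of KLR algebras
were studied by McNamara [M] and by Ma-Shoji-Zhou [MSZ]. The geometry makes
these multiplicities positive in the symmetric case, and this kind of
positivity is in general lost under folding.

Now assume that $\vQ$ is affine, with null root $\delta$. A general
representation $M$ of dimension $n\delta$ is a sum of $n$ distinct
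representations of dimension $\delta$. Lusztig showed in [L3] that the
monodromy of $H^*(\CF_{\Bm}(M))$ factors through $S_n$, and that the
irreducible representations of $S_n$ give elements of the canonical basis.
An algebraic counterpart is the imaginary Schur-Weyl duality of
Kleshchev-Muth [KM]. One is led to ask which representations of $S_n$ occur as
$H^j(\CF_{\Bm}(M))$. In type $\widetilde A$ the varieties $\CF_{\Bm}(M)$
include the regular semisimple Hessenberg varieties. For those, the assertion
that each $H^j$ is a sum of Young permutation modules is, by [BC] and [GP],
the $e$-positivity conjectured by Shareshian-Wachs [SW]. Its ungraded form is
the Stanley-Stembridge conjecture, proved by Hikita [H].

Our purpose is to show that this is a property of all of Lusztig's flag
varieties, for every affine quiver. For partitions $\la$ of $n$, we construct
polynomials $P_{\la,\Bm} \in \BN[q]$ such that
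\begin{equation*}
\sum_j [H^{2j}(\CF_{\Bm}(M))]\, q^j
 = \sum_{\la} P_{\la,\Bm}(q)\, [\operatorname{Ind}_{S_\la}^{S_n} 1].
\end{equation*}
More precisely, on the whole open set of homogeneous regular representations,
$L_{\Bm}$ is a sum of shifts of partial Grothendieck-Springer sheaves
(Theorem 5.2). For KLR algebras, this means that certain alternating sums of
simple modules, which are not classes of modules, still have non-negative
graded characters (Corollary 5.4). After forgetting the grading, the
positivity survives folding (Theorem 3.7 (ii) and Corollary 5.6). We do not
obtain the graded positivity in the folded case. As far as we know, the results
are new in types $\widetilde D$, $\widetilde E$ and in the folded types. We
make no claim of priority for the special case of Hessenberg varieties.

The proof identifies the $P_{\la,\Bm}$ with Laurent coefficients of theta
functions (Theorem 3.6). Their positivity is a theorem of Davison-Mandel [DM]
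in the quantum skew-symmetric case, and of Gross-Hacking-Keel-Kontsevich [GHKK]
in the classical skew-symmetrizable case. For flags with a single proper step,
the elements in question are the Chebyshev elements of Sherman-Zelevinsky [SZ]
and Dupont [D]. Three ideas are borrowed from elsewhere. Our seeds are triangle
products in the sense of Keller [Ke]. Iterating a mutation sequence which fixes
a given element, so as to approach an imaginary direction, is the method of
Mandel-Qin [MQ] for bracelets on surfaces. Restricting the terms of an
expansion by using many seeds at once is the idea of Qin's dominance order [Q].

\section{Affine quivers and foldings}

\para{1.1.}
Let $\BF$ be a field with $q$ elements. We consider a connected species over
$\BF$ without oriented cycles. It consists of a finite set $I$, extensions
$\BF_i$ of $\BF$ of degree $d_i$ ($i \in I$), and an $(\BF_i,\BF_j)$-bimodule
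$B_{ij}$ for each arrow $j \to i$. Let $A$ be its tensor algebra. An $A$-module
$M$ is a family of finite dimensional $\BF_i$-spaces $M_i$ with linear maps
$B_{ij}\otimes_{\BF_j} M_j \to M_i$. Its class in
$Q = \bigoplus_{i}\BZ\alpha_i$ is $[M] = \sum_i (\dim_{\BF_i}M_i)\alpha_i$.
The Euler form is
\begin{equation*}
\lp x,y\rp = \sum_i d_ix_iy_i - \sum_{j\to i}(\dim_{\BF}B_{ij})\,x_jy_i .
\end{equation*}
Note that $\lp\alpha_i,x\rp$ and $\lp x,\alpha_i\rp$ are divisible by $d_i$.
We assume throughout that the symmetrized form
$(x,y) = \lp x,y\rp + \lp y,x\rp$ is of affine type. Let $\delta$ be the
positive generator of its radical.

We call $A$ {\it split} if all $d_i = 1$. Then $A$ is the path algebra of a
quiver $\vQ$ of type $\widetilde A$, $\widetilde D$ or $\widetilde E$. Let
$\sigma$ be an admissible automorphism of such a quiver, and $F$ the composite
of $\sigma$ and the Frobenius map on $\bar\BF\vQ$. The algebra of $F$-fixed
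points is again an algebra as above, called the folding of $\vQ$. Its modules
are the $F$-stable representations of $\vQ$ over $\bar\BF$, and its Euler form
is the restriction of that of $\vQ$ to the $\sigma$-fixed vectors (see [DD]).

\para{1.2.}
We recall some facts from [DR]. The defect is the linear form
$\partial x = \lp\delta,x\rp = -\lp x,\delta\rp$. A module is regular if all
its indecomposable summands have defect $0$. The regular modules form an exact
abelian subcategory. A submodule of a regular module has defect $\le 0$, with
equality if and only if it is regular. We call $M$ {\it homogeneous} if it is
regular and the class of each regular submodule lies in $\BN\delta$. If $A$ is
split, the homogeneous simple regular modules of class $k\delta$ correspond to
the closed points of degree $k$ of the projective line, with at most three
rational points removed.

Let $s_i$ be the reflection of $Q$ in $\alpha_i$. Enumerate
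$I = \{i_1,\dots,i_r\}$ so that each $i_k$ becomes a sink after reversing the
arrows at $i_1,\dots,i_{k-1}$. Put $c = s_{i_1}\cdots s_{i_r}$. There exist an
integer $h>0$ and a rational number $\gamma\ne0$ such that
\begin{equation*}
\tag{1.2.1}
c^hx = x + \gamma(\partial x)\delta \qquad (x\in Q).
\end{equation*}

\para{1.3.}
Let $i$ be a sink, and $M$ a regular module. The map
\begin{equation*}
\varphi : Y = \bigoplus_{j\to i}B_{ij}\otimes M_j \longrightarrow M_i
\end{equation*}
is surjective. The reflection functor replaces $M_i$ by $K = \ker\varphi$, and
gives a module for the species with the arrows at $i$ reversed. Subspaces
$K'\subset K$ and $U_j\subset M_j$ are compatible with the reversed arrows if
and only if $K'\subset\bigoplus_j B_{ij}\otimes U_j$. This functor is an exact
equivalence between the categories of regular modules. It acts on classes by
$s_i$, which carries one Euler form to the other.

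Extend $(i_k)$ periodically to all $k\in\BZ$. We obtain algebras $A_k$, where
$A_0 = A$ and $A_k$ is the reflection of $A_{k-1}$ at the sink $i_k$. A regular
$A$-module $M$ gives regular $A_k$-modules $M(k)$ for all $k\in\BZ$. We
identify all the Grothendieck groups with $Q$ by the reflections. Then $[M(k)]$
and the Euler form do not depend on $k$.

Let $\Pi_k\subset Q$ be the set of classes of simple $A_k$-modules, and put
$Q_k^+ = \BN\Pi_k$. Let $\beta_k\in\Pi_{k-1}$ be the element belonging to the
vertex $i_k$. Then $\Pi_k = s_{\beta_k}\Pi_{k-1}$, and $\Pi_{jr} = c^j\Pi_0$.
Since $i_k$ is a sink for $A_{k-1}$ and a source for $A_k$, we have
\begin{equation*}
\tag{1.3.1}
\begin{aligned}
&\lp\beta_k,\alpha\rp = 0,\quad \lp\alpha,\beta_k\rp\le0
   &&\text{for } \alpha\in\Pi_{k-1},\ \alpha\ne\beta_k,\\
&\lp\alpha',\beta_k\rp\le0 &&\text{for } \alpha'\in\Pi_k.
\end{aligned}
\end{equation*}

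\begin{lem}
\begin{enumerate}
\item[(i)] $\partial\beta_k<0$ for all $k$.
\item[(ii)] $\beta_k\in Q_l^+$ for $l<k$, and $-\beta_k\in Q_l^+$ for $l\ge k$.
\item[(iii)] If $x\in Q_l^+$ for all $l\in\BZ$, then $\partial x = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
The coordinates of $\delta$ are positive in each basis $\Pi_k$. Hence
$\lp\beta_k,\delta\rp>0$ by (1.3.1), which is (i). The real root $\beta_k$ is
either positive or negative with respect to each $\Pi_l$. In passing from
$\Pi_{l-1}$ to $\Pi_l$, the only negative real root which becomes positive is
$-\beta_l$. By (i) this root is not $\beta_k$. So the sign of $\beta_k$ can
change only from positive to negative as $l$ increases, and it does so at
$l = k$. This proves (ii). In (iii) we have $c^{hj}x\in Q_0^+$ for all
$j\in\BZ$, and (1.2.1) gives $\partial x = 0$.
\end{proof}

\section{Theta functions}

\para{2.1.}
Let $L$ be a lattice with a skew-symmetric form $\Lambda : L\times L\to\BZ$.
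By a {\it seed} we mean a linearly independent subset $\Sigma\subset L$, with
positive integers $d_e$ ($e\in\Sigma$), such that the forms
$\kappa_e = \Lambda(e,\,\cdot\,)/d_e$ define a surjection $L\to\BZ^\Sigma$.
Choose a basis of $L$ consisting of vectors dual to the $-\kappa_e$ and a basis
of their common kernel. In this basis the vectors $e$ are the columns of a
skew-symmetrizable exchange matrix of full rank, compatible with $\Lambda$.
Thus this is the usual notion of a seed.

We work in one of the following two cases.
\begin{enumerate}
\item[(a)] All $d_e = 1$, and $\Bk_0 = \BZ[v,v^{-1}]$.
\item[(b)] The $d_e$ are arbitrary, $\Bk_0 = \BZ$ and $v = 1$.
\end{enumerate}
For a commutative $\Bk_0$-algebra $\Bk$, let $\CT$ be the $\Bk$-algebra with
basis $X^p$ ($p\in L$) and product $X^pX^{p'} = v^{\Lambda(p,p')}X^{p+p'}$.
Put $v_e = v^{d_e}$, $L_\Sigma^+ = \BN\Sigma$, and
\begin{equation*}
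C_\Sigma = \{\theta\in L\otimes\BR \mid \kappa_e(\theta)<0
   \text{ for all } e\in\Sigma\}.
\end{equation*}
Let $\widehat\CT_\Sigma$ be the completion of $\CT$ consisting of the series
supported on finitely many translates of $L_\Sigma^+$.

\para{2.2.}
For $e\in\Sigma$, define a piecewise linear bijection $T_e$ and a linear
bijection $T_e^-$ of $L$ by
\begin{equation*}
T_e(p) = p + \max(0,-\kappa_e(p))\,e, \qquad T_e^-(p) = p-\kappa_e(p)e.
\end{equation*}
The map $T_e^-$ preserves $\Lambda$, so it also acts on $\CT$. The mutation of
$\Sigma$ at $e$ is the seed $\Sigma' = \{-e\}\cup T_e(\Sigma-\{e\})$, with the
same integers attached. On the localization of $\CT$ at the elements
$1+v^jX^e$, we have an automorphism
\begin{equation*}
\tag{2.2.1}
\mu_e(X^p) = X^p\prod_{l=1}^{\kappa_e(p)}(1+v_e^{2l-1}X^e).
\end{equation*}
For $\kappa<0$, the product $\prod_{l=1}^{\kappa}$ means the inverse of
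$\prod_{l=\kappa+1}^0$. We have
\begin{equation*}
\tag{2.2.2}
\mu_{-e}^{-1} = T_e^-\circ\mu_e .
\end{equation*}
In fact, both sides fix $X^p$ if $\kappa_e(p) = 0$, and send it to
$X^p+X^{p-e}$ if $\kappa_e(p) = 1$.

\para{2.3.}
Attached to $\Sigma$ is the cluster scattering diagram $\FD_\Sigma$ in
$L\otimes\BR$. It is a collection of cones of codimension one, called walls,
each with an automorphism of $\widehat\CT_\Sigma$ defined over $\Bk_0$. Up to
any given order, only finitely many walls act non-trivially. We combine
overlapping walls and discard trivial ones. For $p\in L$ and a generic point
$\theta$, the sum over broken lines defines the theta function
\begin{equation*}
\vt_{p,\theta}\in X^p+\sum_{0\ne u\in L_\Sigma^+}\Bk_0X^{p+u},
\end{equation*}
which may be an infinite series. We only need the properties listed below.
For case (b), see [GHKK, Thms. 1.12, 1.13, 1.24, 3.5, and the proof of
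Prop. 6.4]. For case (a), see [DM, Thm. 1.1, \S\S2--4, Appendix A].

\begin{thm}[{[GHKK], [DM]}]
\begin{enumerate}
\item[(i)] Each wall lies in a hyperplane $\Lambda(u,\,\cdot\,) = 0$, where
$u\in L_\Sigma^+$ is primitive in $\BZ\Sigma$. We call $u$ its direction.
Crossing the wall multiplies $X^p$ by a power series in $X^u$ with constant
term $1$, and this series equals $1$ if $\Lambda(u,p) = 0$. No wall meets
$C_\Sigma$. The composite of the wall-crossings along a generic path from
$\theta$ to $\theta'$ depends only on the end points, and sends
$\vt_{p,\theta}$ to $\vt_{p,\theta'}$.
\item[(ii)] Let $p,p'\in L$. If $\theta$ is generic and sufficiently close to
$p$, then the coefficient of $X^p$ in $\vt_{p',\theta}$ is $1$ for $p' = p$,
and $0$ otherwise.
\item[(iii)] Let $\Sigma'$ be the mutation of $\Sigma$ at $e$. Then
$\FD_{\Sigma'}$ agrees with $\FD_\Sigma$ on the half space $\kappa_e>0$, and
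with $T_e^-(\FD_\Sigma)$ on the half space $\kappa_e<0$. The cones $C_\Sigma$
and $C_{\Sigma'}$ have a common facet, and crossing it from $C_{\Sigma'}$ to
$C_\Sigma$ in $\FD_\Sigma$ gives $\mu_e$.
\item[(iv)] The coefficients of $\vt_{p,\theta}$ lie in $\BN[v,v^{-1}]$ in
case (a), and in $\BN$ in case (b).
\end{enumerate}
\end{thm}

\para{2.5.}
Write $\vt_p = \vt_{p,\theta}$ for $\theta\in C_\Sigma$. By triangularity, each
$f\in\CT$ has a unique expansion in $\widehat\CT_\Sigma$,
\begin{equation*}
f = \sum_p c_p^\Sigma(f)\,\vt_p \qquad (c_p^\Sigma(f)\in\Bk),
\end{equation*}
where $p$ runs over $\operatorname{supp}f+L_\Sigma^+$. Let $f_\theta$ be the
image of $f$ under the wall-crossings from $C_\Sigma$ to $\theta$. We call it
the transport of $f$ to $\theta$. Only finitely many terms of the expansion can
contribute to a given monomial. Hence Theorem 2.4 (i), (ii) imply the
following.
\par\medskip\noindent
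(2.5.1) \ $c_p^\Sigma(f)$ is the coefficient of $X^p$ in $f_\theta$, for any
generic $\theta$ sufficiently close to $p$.

\begin{lem}
Let $\Sigma'$ be the mutation of $\Sigma$ at $e$. Assume that $f,f'\in\CT$
satisfy $f = \mu_e(f')$. Then $c^{\Sigma'}_{T_e(p)}(f') = c_p^\Sigma(f)$ for
all $p\in L$.
\end{lem}

\begin{proof}
First assume that $\kappa_e(p)\ge0$, so that $T_e(p) = p$. In $\FD_\Sigma$, the
transport of $f$ to $C_{\Sigma'}$ is $f'$. Join $C_{\Sigma'}$ to a generic
point near $p$ by a path inside the half space $\kappa_e>0$. The two diagrams
agree there, and the assertion follows from (2.5.1).

Next assume that $\kappa_e(p)<0$. The mutation of $\Sigma'$ at $-e$ is
$T_e^-(\Sigma)$. So in $\FD_{\Sigma'}$ the transport of $f'$ to
$T_e^-(C_\Sigma)$ is $\mu_{-e}^{-1}(f')$, which equals $T_e^-(f)$ by (2.2.2).
Join $C_\Sigma$ to a generic point near $p$ inside the half space $\kappa_e<0$,
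and apply $T_e^-$ to this path. The assertion follows from Theorem 2.4 (iii)
and (2.5.1).
\end{proof}

\section{Seeds associated to flag varieties}

\para{3.1.}
Fix $n\ge1$ and $s\ge2$, and put $L = Q^s$. For $\Bm = (m_1,\dots,m_s)\in L$ we
set $m_0 = 0$. For an $A$-module $M$, let $\CF_\Bm(M)$ be the set of flags of
submodules
\begin{equation*}
0 = U_0\subset U_1\subset\dots\subset U_s = M, \qquad [U_t] = m_t .
\end{equation*}
For a partition $\la = (\la_1\ge\dots\ge\la_l)$ of $n$, let $\CF_\la(M)$ be the
set of flags whose successive quotients have the classes
$\la_l\delta,\dots,\la_1\delta$, in this order.

Let $\eta^\la$ be the character of the Young permutation module
$\operatorname{Ind}_{S_\la}^{S_n}1$. Suppose that $M$ is a direct sum of
pairwise non-isomorphic simple regular modules of classes
$\rho_1\delta,\rho_2\delta,\dots$, where $\rho$ is a partition of $n$. The
submodules of defect $0$ are then the partial sums, and so
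\begin{equation*}
\tag{3.1.1}
|\CF_\la(M)| = \eta^\la(\rho),
\end{equation*}
the value of $\eta^\la$ at a permutation of cycle type $\rho$.

\para{3.2.}
Define bilinear forms on $L$ by
\begin{equation*}
D(\Bm,\Bm') = \sum_{t=1}^{s-1}\lp m_t,m'_{t+1}-m'_t\rp, \qquad
\Lambda(\Bm,\Bm') = D(\Bm,\Bm')-D(\Bm',\Bm).
\end{equation*}
For $x\in Q$ and $1\le t<s$, let $x^{(t)}\in L$ be the vector whose $t$-th
component is $x$ and whose other components are zero. Then
\begin{equation*}
\tag{3.2.1}
\begin{gathered}
D(x^{(t)},\Bm) = \lp x,m_{t+1}-m_t\rp, \qquad
D(\Bm,x^{(t)}) = -\lp m_t-m_{t-1},x\rp,\\
\Lambda(x^{(t)},\Bm) = \lp x,m_{t+1}-m_t\rp+\lp m_t-m_{t-1},x\rp.
\end{gathered}
\end{equation*}
For $k\in\BZ$, put
\begin{equation*}
\Sigma_k = \{\alpha^{(t)}\mid\alpha\in\Pi_k,\ 1\le t<s\}, \qquad
d_{\alpha^{(t)}} = \lp\alpha,\alpha\rp.
\end{equation*}
This is a seed. In fact, the map
$x\mapsto(\lp\alpha,x\rp/\lp\alpha,\alpha\rp)_{\alpha\in\Pi_k}$ is integral and
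unitriangular, as there are no oriented cycles. By (3.2.1), we can therefore
give the forms $\kappa_e$ any integer values by choosing $m_2,\dots,m_s$ in
turn.

For $0\le t<s$, we define an intermediate set
\begin{equation*}
\Sigma_{k,t} = \{\alpha^{(u)}\mid\alpha\in\Pi_k,\ 1\le u\le t\}\cup
  \{\alpha^{(u)}\mid\alpha\in\Pi_{k-1},\ t<u<s\}.
\end{equation*}
Thus $\Sigma_{k,0} = \Sigma_{k-1}$ and $\Sigma_{k,s-1} = \Sigma_k$.

From now on, we choose the coefficients in one of two ways, corresponding to
the two cases in 2.1.
\begin{enumerate}
\item[(a)] $A$ is split, $\Bk = \BR$, and $v$ is either square root of $q$.
\item[(b)] $A$ is arbitrary, $\Bk = \BZ/(q-1)\BZ$, and $v = 1$.
\end{enumerate}
In both cases $v^2 = q$ in $\Bk$. For a module $M$ over any of the $A_k$, put
\begin{equation*}
\Phi(M) = \sum_{\Bm\in L}v^{-D(\Bm,\Bm)}\,|\CF_\Bm(M)|\,X^\Bm\in\CT .
\end{equation*}

\begin{lem}
For $1\le t<s$, the set $\Sigma_{k,t}$ is the mutation of $\Sigma_{k,t-1}$ at
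$\beta_k^{(t)}$.
\end{lem}

\begin{proof}
Put $\beta = \beta_k$ and $e = \beta^{(t)}$. By (3.2.1) and (1.3.1),
\begin{equation*}
\Lambda(e,\alpha'^{(t-1)}) = -\lp\alpha',\beta\rp\ge0 \quad (\alpha'\in\Pi_k),
\qquad
\Lambda(e,\alpha^{(t+1)}) = \lp\beta,\alpha\rp\ge0 \quad (\alpha\in\Pi_{k-1}).
\end{equation*}
Also $\Lambda(e,x^{(u)}) = 0$ for $|u-t|>1$. So $T_e$ fixes all these vectors.
For $\alpha\in\Pi_{k-1}$ different from $\beta$, we have
$\Lambda(e,\alpha^{(t)}) = (\alpha,\beta)\le0$. Hence
$T_e(\alpha^{(t)}) = (s_\beta\alpha)^{(t)}$. The lemma follows.
\end{proof}

\begin{prop}
Let $M$ be a regular $A$-module, and $k\in\BZ$. There exist
$\Phi_{k,t}\in\CT$ $(0\le t<s)$ such that
\begin{equation*}
\Phi_{k,0} = \Phi(M(k-1)), \qquad \Phi_{k,s-1} = \Phi(M(k)), \qquad
\Phi_{k,t-1} = \mu_{\beta_k^{(t)}}(\Phi_{k,t}).
\end{equation*}
\end{prop}

\begin{proof}
Put $i = i_k$ and $\beta = \beta_k$. We use the notation of 1.3 for the module
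$M(k-1)$, which we write simply as $M$. Coordinates on $Q$ refer to the basis
$\Pi_{k-1}$, and dimensions at the vertex $i$ are taken over $\BF_i$. A
{\it $t$-mixed flag} consists of the following data.
\begin{enumerate}
\item[(1)] Flags $0 = U_{j,0}\subset\dots\subset U_{j,s} = M_j$ for $j\ne i$,
compatible with the arrows not incident to $i$. We put
$Y_u = \bigoplus_{j\to i}B_{ij}\otimes U_{j,u}$.
\item[(2)] Subspaces $0 = K_0\subset\dots\subset K_t$ with
$K_u\subset K\cap Y_u$.
\item[(3)] Subspaces $W_{t+1}\subset\dots\subset W_s = M_i$ with
$W_u\supset\varphi(Y_u)$.
\end{enumerate}
Its type $\Bm\in L$ is defined as follows. The $j$-th coordinate of $m_u$ is
$\dim U_{j,u}$ for $j\ne i$. The $i$-th coordinate is $\dim Y_u-\dim K_u$ for
$u\le t$, and $\dim W_u$ for $u>t$. Let $\Phi_{k,t}$ be the sum of
$v^{-D(\Bm,\Bm)}X^\Bm$ over all $t$-mixed flags. A $0$-mixed flag is a flag in
$M(k-1)$, and an $(s-1)$-mixed flag is a flag in $M(k)$, of the same type in
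each case. This gives the first two equalities.

Put $e = \beta^{(t)}$. Forgetting $W_t$ from a $(t-1)$-mixed flag, or $K_t$
from a $t$-mixed flag, leaves the same kind of data. Fix such data, and put
\begin{equation*}
a = \dim W_{t+1}-\dim\varphi(Y_t), \qquad b = \dim(K\cap Y_t)-\dim K_{t-1}.
\end{equation*}
Let $p$ be the type obtained by taking $W_t = \varphi(Y_t)$. It is also the
type obtained by taking $K_t = K\cap Y_t$. The type $p+je$ arises when
$\dim W_t/\varphi(Y_t) = j$, or when $K_t$ has codimension $j$ in $K\cap Y_t$,
respectively. The numbers of such choices are
$v_e^{j(a-j)}\qbin aj$ and $v_e^{j(b-j)}\qbin bj$, where the brackets are the
balanced Gaussian binomial coefficients in $v_e$.

Since $i$ is a sink, $\lp\beta,p_u\rp = d_ip_{u,i}$ and
$\lp p_u,\beta\rp = d_i(p_{u,i}-\dim Y_u)$. Hence (3.2.1) gives
$D(e,p) = d_ia$, $D(p,e) = d_ib$ and $D(e,e) = -d_i$. It follows that
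\begin{equation*}
\kappa_e(p) = a-b, \qquad D(p+je,p+je) = D(p,p)+d_ij(a+b-j).
\end{equation*}
In particular, $X^{p+je} = v_e^{j(a-b)}X^pX^{je}$. Apart from the common factor
$v^{-D(p,p)}$, the contributions of our data to $\Phi_{k,t-1}$ and to
$\Phi_{k,t}$ are therefore
\begin{align*}
\sum_jv_e^{-jb}\qbin ajX^{p+je} &= X^p\prod_{l=1-b}^{a-b}(1+v_e^{2l-1}X^e),\\
\sum_jv_e^{-ja}\qbin bjX^{p+je} &= X^p\prod_{l=1-b}^{0}(1+v_e^{2l-1}X^e).
\end{align*}
By (2.2.1), $\mu_e$ sends the second expression to the first. The proposition
is proved.
\end{proof}

\para{3.5.}
Let $\la$ be a partition of $n$ with at most $s$ parts, completed by zeros.
Define $p(\la)\in L$ by
\begin{equation*}
p(\la)_t-p(\la)_{t-1} = \la_{s+1-t}\,\delta \qquad (1\le t\le s).
\end{equation*}
Then $\CF_{p(\la)}(M) = \CF_\la(M)$. Let $\vt_\la = \vt_{p(\la)}$ be the theta
function for the seed $\Sigma_0$. It is defined over $\Bk_0$, and depends only
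on $\la$, $s$ and the Euler form. If $\la$ has more than $s$ parts, we put
$\vt_\la = 0$. We can now state the main results.

\begin{thm}
Let $M$ be a homogeneous $A$-module of class $n\delta$. In both cases (a) and
(b), we have
\begin{equation*}
\Phi(M) = \sum_\la|\CF_\la(M)|\,\vt_\la ,
\end{equation*}
where $\la$ runs over the partitions of $n$.
\end{thm}

\begin{thm}
Fix the Euler form, and take $\Bm\in L$ with $m_s = n\delta$.
\begin{enumerate}
\item[(i)] In the split case, there exist unique polynomials
$P_{\la,\Bm}\in\BN[q]$ such that
\begin{equation*}
|\CF_\Bm(M)| = \sum_\la P_{\la,\Bm}(q)\,|\CF_\la(M)|
\end{equation*}
for every finite field $\BF$ and every homogeneous $M$ of class $n\delta$.
\item[(ii)] In general, there exist integers $a_{\la,\Bm}\ge0$ such that
\begin{equation*}
|\CF_\Bm(M)|\equiv\sum_\la a_{\la,\Bm}\,|\CF_\la(M)| \pmod{q-1}
\end{equation*}
for every $\BF$, every $A$ with the given Euler form, and every homogeneous $M$
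of class $n\delta$.
\end{enumerate}
\end{thm}

The proofs occupy the next section.

\section{The proof of Theorem 3.6 and Theorem 3.7}

\para{4.1.}
Let $M$ be homogeneous of class $n\delta$, and put $f_k = \Phi(M(k))$. We write
$\FD_k$, $C_k$, $L_k^+$ for the objects attached to the seed $\Sigma_k$. Thus
$L_k^+$ consists of the $u\in L$ with $u_s = 0$ and $u_t\in Q_k^+$ for all $t$.
Put $o = (0,\dots,0,n\delta)$. Then $f_k$ is supported on $o+L_k^+$. We have to
determine the numbers $c_p = c_p^{\Sigma_0}(f_0)$, and we may assume that
$p\in o+L_0^+$.

By Lemma 3.3 and Proposition 3.4, the seeds $\Sigma_k$ and the elements $f_k$
lie along a sequence of mutations which is infinite in both directions. The
mutations are made at the vectors $\beta_k^{(t)}$, in the lexicographic order
of $(k,t)$. We say that $p\in L$ is {\it dominant} if
\begin{equation*}
\Lambda(\beta_k^{(t)},p)\ge0 \qquad\text{for all } k\in\BZ,\ 1\le t<s.
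\end{equation*}

\begin{lem}
If $c_p\ne0$, then $p$ is dominant.
\end{lem}

\begin{proof}
Apply to $p$ the bijections $T_e$ along the sequence, and their inverses in the
backward direction. We obtain $p^k\in L$ for $k\in\BZ$, with $p^0 = p$. By
Lemma 2.6, $c^{\Sigma_k}_{p^k}(f_k)\ne0$. Hence $p^k\in o+L_k^+$.

Fix $t<s$. Between $\Sigma_{k-1}$ and $\Sigma_k$, only the mutation at
$\beta_k^{(t)}$ affects the $t$-th component. So
\begin{equation*}
p_t^k = p_t^{k-1}+\ve_{k,t}\beta_k \quad\text{with } \ve_{k,t}\in\BN.
\end{equation*}
It follows that
\begin{equation*}
p_t^k = p_t^l+\sum_{l<j\le k}\ve_{j,t}\beta_j \quad (l\le k), \qquad
p_t^k = p_t^l+\sum_{k<j\le l}\ve_{j,t}(-\beta_j) \quad (l\ge k).
\end{equation*}
By Lemma 1.4 (ii), both right hand sides lie in $Q_l^+$. Thus
$\partial p_t^k = 0$ for every $k$, by Lemma 1.4 (iii). Since
$\partial\beta_k<0$, all the $\ve_{k,t}$ vanish. Hence every map $T_e$ in the
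sequence fixes $p$, which means that $p$ is dominant.
\end{proof}

For $l<k$, we consider the open convex cone
\begin{equation*}
\Omega_{l,k} = \{\theta\in L\otimes\BR\mid\Lambda(\beta_j^{(t)},\theta)>0
  \text{ for } l<j\le k,\ 1\le t<s\}.
\end{equation*}

\begin{lem}
Let $l<k$.
\begin{enumerate}
\item[(i)] The diagrams $\FD_j$ $(l\le j\le k)$ agree on $\Omega_{l,k}$. In
particular, the direction of a wall meeting $\Omega_{l,k}$ lies in $L_j^+$ for
all these $j$.
\item[(ii)] We have $C_k\subset\Omega_{l,k}$, and the transport of $f_l$ to
$C_k$ in $\FD_l$ is $f_k$. In particular, $f_k$ is supported on $o+L_l^+$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) follows by repeated use of Theorem 2.4 (iii). We show (ii). Let $\Sigma$ be
a seed in the sequence, coming after $\Sigma_l$. Let $\Omega$ be the
intersection of the half spaces $\kappa_{e'}>0$, where $e'$ runs over the
vectors mutated between $\Sigma_l$ and $\Sigma$. As in (i), $\FD_l$ agrees with
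$\FD_\Sigma$ on $\Omega$. By Lemma 1.4 (ii), each $-e'$ lies in $L_\Sigma^+$,
and also in $L_{\Sigma'}^+$ for every later seed $\Sigma'$. Hence $C_\Sigma$
and $C_{\Sigma'}$ are contained in $\Omega$. In particular,
$C_k\subset\Omega_{l,k}$.

Now let $\Sigma'$ be the next seed, obtained by the mutation at $e$. A short
segment through the common facet of $C_\Sigma$ and $C_{\Sigma'}$ lies in the
convex set $\Omega$. So the wall-crossing from $C_\Sigma$ to $C_{\Sigma'}$ is
$\mu_e^{-1}$ also in $\FD_l$. By induction and Proposition 3.4, the transport
of $f_l$ to $C_k$ is $f_k$. The last assertion holds since the wall-crossings
of $\FD_l$ change exponents only by elements of $L_l^+$.
\end{proof}

\begin{prop}
Let $p\in o+L_0^+$ be dominant. If every $p_t$ is a multiple of $\delta$, then
$c_p = |\CF_p(M)|$. Otherwise $c_p = 0$.
\end{prop}

\begin{proof}
Consider the finite set $\CN = \{u\in L_0^+\mid p-o-u\in L_0^+\}$. We compute
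with series supported on $o+L_0^+$, modulo those whose support does not meet
$o+\CN$. The wall-crossings of $\FD_0$ act on this quotient, and a wall whose
direction is not in $\CN$ acts trivially. Since $\CN$ is finite, Lemma 1.4
(iii) allows us to choose $k>0$ with the following property.
\par\medskip\noindent
(4.4.1) \ If $u\in\CN$ lies in $L_l^+$ for all $|l|\le k$, then
$\partial u_t = 0$ for all $t$.
\par\medskip
By Lemma 4.3 (ii), $f_k$ is supported on $o+L_l^+$ for all $l\le k$. By
(4.4.1), only those flags in $M(k)$ whose members have defect $0$ contribute to
the image of $f_k$ in our quotient. These are the flags of regular submodules.
Under the reflection functors they correspond to the flags of regular
submodules of $M$, with the same types. As $M$ is homogeneous, these types
$\Bm$ lie in $(\BN\delta)^s$, and for them $D(\Bm,\Bm) = 0$. Thus in the
quotient,
\begin{equation*}
\tag{4.4.2}
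f_k = \sum_{\Bm\in(\BN\delta)^s}|\CF_\Bm(M)|\,X^\Bm .
\end{equation*}

The open convex cone $\Omega_{-k,k}$ contains $C_k$. Since $p$ is dominant, it
lies in the closure of this cone. So we can join $C_k$ to a generic point
$\theta$, as close to $p$ as we like, by a generic path inside $\Omega_{-k,k}$.
Consider a wall of $\FD_0$ on this path, with direction $u\in\CN$. By Lemma 4.3
(i) and (4.4.1), we have $\lp u_t,\delta\rp = \lp\delta,u_t\rp = 0$ for all
$t$. By (3.2.1), $\Lambda(u,\Bm) = 0$ for every $\Bm\in(\BN\delta)^s$. Hence
the wall fixes each monomial in (4.4.2).

By Lemma 4.3 (ii), the transport of $f_0$ to $C_k$ is $f_k$. We conclude that
the transport of $f_0$ to $\theta$ is still given by (4.4.2) in the quotient.
Since $p\in o+\CN$, the proposition follows from (2.5.1).
\end{proof}

\para{4.5.}
We prove Theorem 3.6. Let $p\in(\BN\delta)^s$ with $p_s = n\delta$, and write
$p_t-p_{t-1} = r_t\delta$. The set $\CF_p(M)$ is empty unless all $r_t\ge0$.
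By (3.2.1),
\begin{equation*}
\Lambda(\beta_k^{(t)},p) = -(\partial\beta_k)(r_{t+1}-r_t).
\end{equation*}
So $p$ is dominant if and only if $r_1\le\dots\le r_s$. By Lemma 4.2 and
Proposition 4.4, we have $c_p = 0$ unless $p = p(\la)$ for some $\la$, and
$c_{p(\la)} = |\CF_\la(M)|$. Theorem 3.6 is proved.

\para{4.6.}
We prove Theorem 3.7. In case (b), let $a_{\la,\Bm}$ be the coefficient of
$X^\Bm$ in $\vt_\la$. It lies in $\BN$ by Theorem 2.4 (iv). Comparing the
coefficients of $X^\Bm$ in Theorem 3.6, we obtain (ii).

In case (a), write the coefficient of $X^\Bm$ in $\vt_\la$ as
$v^{-D(\Bm,\Bm)}G_\la(v)$. Then $G_\la\in\BN[v,v^{-1}]$, and
\begin{equation*}
\tag{4.6.1}
|\CF_\Bm(M)| = \sum_\la G_\la(\pm\sqrt q)\,|\CF_\la(M)|
\end{equation*}
holds for both signs. For large $q$, take for $M$ a sum of $n$ non-isomorphic
homogeneous modules of class $\delta$. Then each $|\CF_\la(M)|$ is a positive
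integer independent of $q$. Comparing the two signs and using positivity, we
see that no odd power of $v$ occurs in any $G_\la$. The total contribution of
the negative powers of $v$ to (4.6.1) is then a non-negative integer which
tends to $0$ as $q\to\infty$. Hence no negative power occurs either. Thus
$G_\la(v) = P_{\la,\Bm}(v^2)$ with $P_{\la,\Bm}\in\BN[q]$.

For large $q$, every cycle type $\rho$ can be realized in (3.1.1). The
characters $\eta^\la$ are linearly independent, so the $P_{\la,\Bm}$ are
unique. This proves (i).

\section{KLR algebras and canonical bases}

\para{5.1.}
Let $\vQ$ be a quiver of type $\widetilde A$, $\widetilde D$ or $\widetilde E$
without oriented cycles. Let $E$ be its representation space of dimension
$n\delta$ over $\bar\BF$. We have open subsets $E^{rs}\subset E^h\subset E$
defined over $\BF$. Here $E^h$ consists of the homogeneous representations, and
$E^{rs}$ of the sums of $n$ pairwise non-isomorphic homogeneous representations
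of dimension $\delta$. In this section we regard $\CF_\Bm(M)$ as a projective
variety. It is the fibre at $M$ of a proper map
$\pi_\Bm : \widetilde\CF_\Bm\to E$, where $\widetilde\CF_\Bm$ is smooth of
dimension $\dim E+D(\Bm,\Bm)$, if non-empty. Put $L_\Bm = (\pi_\Bm)_*\Ql$, and
define $\pi_\la$ and $L_\la$ in the same way from $\CF_\la(M)$.

Ordering the $n$ summands defines an $S_n$-covering of $E^{rs}$, and $\pi_\la$
restricts to its quotient by $S_\la$. Thus $L_\la|_{E^{rs}}$ is the local
system attached to $\operatorname{Ind}_{S_\la}^{S_n}1$. Write
$P_{\la,\Bm} = \sum_jP_{\la,\Bm,j}\,q^j$.

\begin{thm}
There is an isomorphism of complexes on $E^h$,
\begin{equation*}
L_\Bm\simeq\bigoplus_{\la,j}L_\la[-2j]^{\oplus P_{\la,\Bm,j}} .
\end{equation*}
In particular, for $M\in E^{rs}$, the variety $\CF_\Bm(M)$ has no odd
cohomology, and the monodromy representation on $H^{2j}(\CF_\Bm(M),\Ql)$ is
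$\bigoplus_\la(\operatorname{Ind}_{S_\la}^{S_n}1)^{\oplus P_{\la,\Bm,j}}$.
\end{thm}

\begin{proof}
Let $K_1$ be the restriction of $L_\Bm$ to $E^h$, and $K_2$ that of
$\bigoplus L_\la[-2j](-j)^{\oplus P_{\la,\Bm,j}}$. The latter makes sense since
$P_{\la,\Bm,j}\ge0$. Both complexes are defined over $\BF$ and pure of weight
$0$, being built from proper direct images of constant sheaves on smooth
varieties. By Theorem 3.7 (i), they have the same trace function over every
finite extension of $\BF$. Hence they have the same class in the Grothendieck
group ([La, Thm. 1.1.2]).

The $k$-th perverse cohomology sheaves of $K_1$ and $K_2$ are pure of weight
$k$. So there is no cancellation between different degrees, and for each $k$
these two perverse sheaves have the same composition factors. Over $\bar\BF$, a
pure complex is the direct sum of its shifted perverse cohomology sheaves, and
these are semisimple ([BBD, 5.3.8, 5.4.5]). The theorem follows.
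\end{proof}

The composition factors were compared over $\BF$. Hence the proof also shows
that, for $M\in E^{rs}(\BF)$, the eigenvalues of Frobenius on
$H^{2j}(\CF_\Bm(M),\Ql)$ are $q^j$ times roots of unity.

\para{5.3.}
For a partition $\nu$ of $n$, let $\CL_\nu$ be the local system on $E^{rs}$
given by the corresponding irreducible representation of $S_n$, where
$\nu = (n)$ gives the trivial one. Its intersection complex is an element
$b_\nu$ of the canonical basis ([L3]). Let $R(n\delta)$ be the KLR algebra of
$\vQ$ in characteristic $0$, with the geometric parameters. By [VV] and [R],
the element $b_\nu$ corresponds to a self-dual simple $R(n\delta)$-module
$V_\nu$. A word $\Bi$ of weight $n\delta$ determines a type $\Bm$ of complete
flags, and the graded dimension $\dim_v e(\Bi)V_\nu$ is the graded multiplicity
of $b_\nu$ in $L_\Bm[\dim\widetilde\CF_\Bm]$.

Let $K_{\nu\la}$ be the Kostka numbers. Define virtual modules $Z_\la$ in the
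Grothendieck group of $R(n\delta)$ by the unitriangular system
\begin{equation*}
[V_\nu] = \sum_\la K_{\nu\la}Z_\la .
\end{equation*}
Thus the $Z_\la$ are related to the simple modules as the monomial symmetric
functions are to the Schur functions. For example,
$Z_{(2)} = [V_{(2)}]-[V_{(1,1)}]$.

\begin{cor}
For every partition $\la$ and every word $\Bi$, we have
\begin{equation*}
\dim_v e(\Bi)Z_\la = v^{-D(\Bm,\Bm)}P_{\la,\Bm}(v^2)\in\BN[v,v^{-1}].
\end{equation*}
\end{cor}

\begin{proof}
The multiplicity of $b_\nu$ can be read off on $E^{rs}$. By Theorem 5.2 and
Young's rule, it equals $v^{-D(\Bm,\Bm)}\sum_\la K_{\nu\la}P_{\la,\Bm}(v^2)$.
It remains to invert the Kostka matrix.
\end{proof}

\para{5.5.}
Let $\sigma$ be an admissible automorphism of $\vQ$, and $F$ the twisted
Frobenius map of 1.1. Assume that $\Bm$ is $\sigma$-fixed, and let
$a_{\la,\Bm}$ be the integers of Theorem 3.7 (ii) for the folding of $\vQ$. Let
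$M\in E^{rs}$ be $F$-stable. Then $F$ permutes the $n$ summands of $M$, with
some cycle type $\rho$, and acts on $\CF_\Bm(M)$.

\begin{cor}
If $q$ is sufficiently large in terms of $\vQ$, $\sigma$ and $\Bm$, then
\begin{equation*}
\sum_jq^{-j}\operatorname{Tr}\bigl(F,H^{2j}(\CF_\Bm(M),\Ql)\bigr)
 = \sum_\la a_{\la,\Bm}\,\eta^\la(\rho).
\end{equation*}
Thus the folded trace, as a function of $\rho$, is the character of a direct
sum of Young permutation modules.
\end{cor}

\begin{proof}
Let $\tau_j$ be the $j$-th term on the left. Some power of $F$ is an untwisted
Frobenius map. Hence the eigenvalues of $q^{-j}F$ on $H^{2j}$ are roots of
unity. So $\tau_j$ is an algebraic integer, bounded by $\dim H^{2j}$, which is
independent of $q$ by Theorem 5.2. The eigenvalues in different degrees have
different absolute values under every complex embedding. So the rationality of
the zeta function shows that $\tau_j$ is rational. Thus $\tau_j\in\BZ$.

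The $F$-fixed points of $\CF_\Bm(M)$ are the flags in the corresponding
homogeneous module over the folded algebra. By the trace formula, Theorem 3.7
(ii) and (3.1.1),
\begin{equation*}
\sum_j\tau_j\equiv\sum_jq^j\tau_j\equiv\sum_\la a_{\la,\Bm}\,\eta^\la(\rho)
 \pmod{q-1}.
\end{equation*}
The two ends are bounded independently of $q$, so they are equal for large $q$.
\end{proof}

\remarks{5.7.}
(i) Let $\vQ$ be of type $\widetilde D_4$, with the center as the sink, and let
$n = 2$. Then $M\in E^{rs}$ is a configuration of four general lines in
$\mathbf P^3$. Take $m_1 = (2;1,1,1,0)$, $m_2 = (3;1,1,1,1)$ and
$m_3 = 2\delta$. A flag of this type consists of a transversal to the first
three lines, a plane containing it, and a point of the fourth line in that
plane. Hence $\CF_\Bm(M)$ is a quadric surface blown up at two points, which
correspond to the two transversals of all four lines. Here
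$P_{(2),\Bm} = (1+q)^2$ and $P_{(1,1),\Bm} = q$.

(ii) Let $\vQ$ consist of a path $0\to1\to\dots\to n$ and one more arrow
$0\to n$. Let $M$ have an $n$-dimensional space at each vertex, identity maps
along the path, and an endomorphism $g$ on the remaining arrow. Then $M$ is
homogeneous. Let $h$ be a Hessenberg function, that is, a non-decreasing map of
$\{1,\dots,n\}$ to itself with $h(t)\ge t$. Take $s = n$, and let the $j$-th
coordinate of $m_t$ be $\min(h(t),\max(t,j))$. Let $(U_t)$ be the flag at the
vertex $0$. Comparing dimensions, one finds that every subspace at every other
vertex is a member of this flag. So $\CF_\Bm(M)$ is the Hessenberg variety
$\{(U_t)\mid gU_t\subset U_{h(t)}\}$. In this case Theorem 5.2, together with
[BC] or [GP], is the $e$-positivity statement of [SW].

(iii) Corollary 5.6 concerns the sum over all degrees. Our argument does not
give the corresponding statement in each degree. For that one would need
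Theorem 2.4 (iv) for the quantum theta functions of the folded seeds
$\Sigma_k$, and this is not covered by [DM].

\end{document}
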